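\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\overline{\partial}}

\title[One-sided stable minimal surfaces]{One-sided stable minimal surfaces in $3$-manifolds of nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a properly embedded stable minimal surface of infinite genus and infinite total curvature in a complete flat $3$-manifold. Thus Fischer-Colbrie's finiteness theorem is false for one-sided surfaces. We also prove that complete one-sided minimal surfaces of finite index are parabolic in orientable $3$-manifolds with $Ric\geq 0$, and compact in closed $3$-manifolds with $Ric>0$.
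\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be an orientable Riemannian $3$-manifold with nonnegative Ricci curvature and $\Sigma$ a complete minimal surface immersed in $M$. When $\Sigma$ is two-sided, the consequences of stability are well understood. Fischer-Colbrie and Schoen \cite{fcs} showed that a stable $\Sigma$ is totally geodesic. If $\Sigma$ just has finite index, then Fischer-Colbrie \cite{fc} proved that it has finite topology and finite total curvature, $\int_\Sigma|A|^2<\infty$, and that it is compact or parabolic. If moreover $M$ is closed and $Ric>0$, then $\Sigma$ is compact. See Meeks, P\'erez and Ros \cite{mpr} for an account of this theory.

\vspace{.2cm}

One-sided surfaces appear when area is minimized modulo $2$, and it is a natural question whether Fischer-Colbrie's theorem holds for them. The usual arguments do not apply: there are no positive test functions, and stability does not pass to coverings. In $\R^3$, Ross \cite{ross} ruled out complete one-sided stable surfaces of finite total curvature and Ros \cite{ros} removed the curvature assumption. Ros also classified the least area surfaces in the quotients of $\R^3$ by one or two translations. The nonflat ones are quotients of the helicoid and of Scherk's surfaces, so they have finite total curvature. As far as we know, the question has remained open for screw motion quotients and for curved ambient spaces.

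\vspace{.2cm}

In this paper we decide which of the conclusions above remain true for one-sided surfaces of finite index. The finiteness of the topology and of the total curvature both fail, even for stable embedded surfaces in flat manifolds. Let $S_\theta$ be the screw motion of $\R^3$ that rotates by the angle $\theta$ around the vertical axis and translates by $(0,0,1)$.

\begin{theorem}\label{teor1}
If $\theta/\pi$ is irrational, then the flat manifold $\R^3/S_\theta$ contains a connected, properly embedded, one-sided stable minimal surface with infinite genus and infinite total curvature.
\end{theorem}

On the other hand, parabolicity and compactness survive. For an orthonormal basis $e_1,e_2$ of the tangent plane of $\Sigma$ we write
\[
q=Ric(e_1)+Ric(e_2).
\]

\begin{theorem}\label{teor2}
Let $\Sigma$ be a complete, noncompact, one-sided minimal surface of finite index immersed in an orientable $3$-manifold with $Ric\geq0$. Then $\Sigma$ is parabolic and $\int_\Sigma q<\infty$. If $\Sigma$ is stable, then
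\begin{equation}\label{4pi}
\int_\Sigma q\leq 4\pi,
\end{equation}
and the constant $4\pi$ is the best possible.
\end{theorem}

\begin{corollary}\label{coro}
In a closed $3$-manifold of positive Ricci curvature, every complete immersed one-sided minimal surface of finite index is compact.
\end{corollary}

We describe the two arguments. The surface of Theorem \ref{teor1} is obtained by minimizing area among the surfaces that cross the screw axis an odd number of times. The tubes around the axis are flat tori. Because of the irrational twist, the slope of their shortest curves keeps changing as the radius grows. A least area surface has to follow these changes, and only a nonorientable piece can change the slope. This last mechanism is familiar from the work of Bredon and Wood \cite{bw} on surfaces in lens spaces.

\vspace{.2cm}

For Theorem \ref{teor2} we build test functions from the sections of a quaternionic line bundle on the two-sided cover. This is a compactly supported version of the use of antipodally equivariant meromorphic maps in \cite{ross,ros}. The sections are produced by the relative index idea of Gromov and Lawson \cite{gl}, with a small potential as in Zhang \cite{zhang} and Cecchini and Zeidler \cite{cz}. In our case only the Riemann--Roch theorem is needed. Index theory has recently been used by Stryker \cite{stryker} to give a new proof that complete two-sided stable surfaces in $\R^3$ are flat.

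\section{Preliminaries}

Surfaces are connected and without boundary unless otherwise stated. Let $\Sigma$ be a one-sided minimal surface immersed in an orientable $3$-manifold $M$. Then $\Sigma$ is nonorientable. Its two-sided cover $X$ is a connected Riemann surface, and the deck transformation $\tau:X\longrightarrow X$ is an antiholomorphic isometry which changes the sign of the unit normal $N$. A function $u$ on $X$ is {\it even} if $u\circ\tau=u$ and {\it odd} if $u\circ\tau=-u$. Normal vector fields on $\Sigma$ correspond to odd functions.

\vspace{.2cm}

Let $A$ be the second fundamental form and $K$ the Gauss curvature. The Gauss equation gives $Ric(N)+|A|^2=q-2K$, and so the {\it index form} is
\[
Q(u)=\int_X|\nabla u|^2+(2K-q)u^2 .
\]
The {\it index} of $\Sigma$ is the supremum of the dimensions of the spaces of compactly supported odd functions where $Q$ is negative definite. The surface is {\it stable} if its index is $0$. A noncompact surface is {\it parabolic} if it has no positive Green function.

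\begin{lemma}\label{lemaV}
If $\Sigma$ has finite index, there is a continuous even function $V\geq0$ with compact support such that
\begin{equation}\label{QV}
Q(u)+\int_XVu^2\geq0
\end{equation}
for every odd Lipschitz function $u$ with compact support. If $\Sigma$ is stable we can take $V=0$.
\end{lemma}

\begin{proof}
The surface is stable outside some compact set, since otherwise there would be infinitely many odd functions with disjoint supports and $Q<0$. Take smooth even functions with $\chi_1^2+\chi_2^2=1$, where $\chi_1$ has compact support and $\chi_2$ vanishes near that set. Then $Q(\chi_2u)\geq0$ and
\[
Q(u)=Q(\chi_1u)+Q(\chi_2u)-\int_X(|\nabla\chi_1|^2+|\nabla\chi_2|^2)u^2 .
\]
So we can take $V=|\nabla\chi_1|^2+|\nabla\chi_2|^2+|q-2K|\chi_1^2$.
\end{proof}

By a {\it line bundle} $L$ we mean a Hermitian complex line bundle with a unitary connection. In a local unit frame $\nabla=d-i\beta$, with $\beta$ a real $1$-form, and the {\it curvature} of $L$ is the function $\Theta$ given by $d\beta=\Theta\,dA$. On a closed surface, $\int\Theta=2\pi\deg L$. The canonical bundle $\Lambda^{1,0}$ has curvature $-K$. We denote by $\db$ the $(0,1)$ part of the connection and by $\db^*$ its formal adjoint. We will use three standard facts.

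\begin{itemize}
\item[$a)$] For a section $s$ with compact support,
\begin{equation}\label{bochner}
\int|\nabla s|^2=2\int|\db s|^2+\int\Theta|s|^2 .
\end{equation}
\item[$b)$] If $\db s=0$, then $\Delta|s|^2\geq-2\Theta|s|^2$.
\item[$c)$] If $\alpha$ is an $L$-valued $(0,1)$-form, then its conjugate $\overline\alpha$ is a section of $\Lambda^{1,0}\otimes L^*$ and $|\db\,\overline\alpha|=|\db^*\alpha|$.
\end{itemize}

\section{Screw motion spaces}

In order to prove also that (\ref{4pi}) is sharp, we consider a class of spaces slightly larger than the flat ones. Let $P$ be the plane with a smooth rotationally symmetric metric $dr^2+f(r)^2d\phi^2$ such that
\[
f \mbox{ is concave}\qquad\mbox{and}\qquad ar\leq f(r)\leq r\ \mbox{ for some } a>0 .
\]
Let $M_\theta$ be the quotient of $P\times\R$ by the screw motion
\[
S_\theta(r,\phi,z)=(r,\phi+\theta,z+1).
\]
It is a complete orientable manifold of nonnegative sectional curvature, diffeomorphic to an open solid torus. For $f(r)=r$ we get $\R^3/S_\theta$.

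\subsection{The tubes around the axis}

We write $U_R=\{r<R\}\subset M_\theta$ and $T_R=\partial U_R$. The torus $T_r$ is flat and has area $2\pi f(r)$. It is the quotient of the $(\phi,z)$-plane by the lattice generated by
\[
m=(2\pi,0)\qquad\mbox{and}\qquad \ell=(\theta,1),
\]
and we identify this lattice with $H_1(T_r,\Z)$. The curve $m$ bounds a disc in $M_\theta$, while $\ell$ generates $\pi_1(M_\theta)$. The length of any cycle in the class $v=pm+n\ell$ is at least
\[
|v|_r=\sqrt{f(r)^2(2\pi p+n\theta)^2+n^2}.
\]
We are interested in the classes congruent to $m$ modulo $2$, and we put
\[
\mathcal V=\{pm+n\ell\ /\ p \mbox{ odd},\ n\mbox{ even}\},\qquad \lambda(r)=\min_{v\in\mathcal V}|v|_r .
\]

\begin{lemma}\label{lattice}
\begin{itemize}
\item[$i)$] If $r\leq R$, then $(r/R)\,|v|_R\leq|v|_r\leq|v|_R$.
\item[$ii)$] If $\theta/\pi$ is irrational, then $\lambda(R)/R\rightarrow0$ as $R\rightarrow\infty$. However, for each $v\in\mathcal V$ there is $c_v>0$ with $|v|_r\geq c_vr$ for all $r$.
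\end{itemize}
\end{lemma}

\begin{proof}
Item $i)$ holds because $f$ is increasing and concave, with $f(0)=0$. If $\theta/\pi$ is irrational, the numbers $2\pi p+n\theta$ with $p$ odd and $n$ even form a dense subset of $\R$ which does not contain $0$. Now $ii)$ follows from
\[
a\,|2\pi p+n\theta|\,r\leq|v|_r\leq|2\pi p+n\theta|\,r+|n| .\qedhere
\]
\end{proof}

\subsection{The least area surface}

\begin{proposition}\label{existence}
For every $\theta$ there is a connected, properly embedded, stable minimal surface $\Sigma_\theta\subset M_\theta$ with the following properties.
\begin{itemize}
\item[$i)$] If $T_r$ is transverse to $\Sigma_\theta$, then the class of $\Sigma_\theta\cap T_r$, for any orientation of its components, lies in $\mathcal V$.
\item[$ii)$] For every $R>0$,
\begin{equation}\label{growth}
\tfrac12R\,\lambda(R)\leq Area(\Sigma_\theta\cap U_R)\leq R\,\lambda(R)+2\pi R .
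\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Consider the double cover $\widehat M=(P\times\R)/S_\theta^2$ and its deck transformation $\sigma$. We say that a set $\Omega\subset\widehat M$ is {\it odd} if $\sigma(\Omega)$ is the complement of $\Omega$, up to measure zero. Let $\mathcal A(\Omega,R)$ be one half of the perimeter of $\Omega$ in the open region $\{r<R\}$. This is the area in $U_R$ of the projection of $\partial\Omega$.

For $v=pm+n\ell\in\mathcal V$, the function
\[
\cos\Big(\frac n2\,\phi-\big(\pi p+\frac{n\theta}2\big)z\Big)
\]
is well defined away from the axis of $P\times\R$, because $n$ is even. It changes sign under $S_\theta$, because $p$ is odd. So the set $\Omega_v\subset\widehat M$ where it is positive is odd. The projection of $\partial\Omega_v$ is helicoidal, and it meets each $T_r$ orthogonally along parallel closed geodesics of total length $|v|_r$. If $v$ realizes $\lambda(R)$, Lemma \ref{lattice} gives
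\[
\mathcal A(\Omega_v,R)=\int_0^R|v|_r\,dr\leq R\,\lambda(R).
\]

Being odd is a closed condition in $L^1_{loc}$. Hence for each positive integer $k$ there is an odd set $\Omega^k$ which minimizes $\mathcal A(\,\cdot\,,k)$. Let $R<k$. If we replace $\Omega^k$ by $\Omega_v$ in $\{r<R\}$ we obtain another odd set, and the boundary created along $\{r=R\}$ projects into $T_R$. Therefore
\begin{equation}\label{upper}
\mathcal A(\Omega^k,R)\leq R\,\lambda(R)+2\pi R .
\end{equation}
A subsequence converges in $L^1_{loc}$ to an odd set $\Omega$ which satisfies (\ref{upper}) for all $R$. Moreover $\Omega$ minimizes the perimeter among the odd sets that agree with it outside a compact set. This is the usual compactness argument for minimizers, see Giusti \cite{giusti}: a competitor is glued to $\Omega^k$ along a torus $\{r=R\}$ on which the traces of $\Omega^k$ converge, and this gluing preserves oddness.

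In a ball disjoint from its image by $\sigma$, any modification of $\Omega$ extends to an odd one. So $\Omega$ is a perimeter minimizer in such a ball and, by the regularity theorem in dimension $3$, its boundary is a smooth embedded minimal surface. The projection $\Sigma'=\partial\Omega/\sigma$ is a properly embedded, possibly disconnected, minimal surface in $M_\theta$. The flow of a compactly supported vector field on $M_\theta$ lifts to a flow which takes odd sets to odd sets. Hence each component of $\Sigma'$ is stable.

Take a loop transverse to $\Sigma'$ which generates $\pi_1(M_\theta)$. It lifts to a path from $\Omega$ to its complement, so it crosses $\Sigma'$ an odd number of times. Let $\Sigma_\theta$ be a component which is crossed an odd number of times. As $\Sigma_\theta$ is properly embedded, its intersection number modulo $2$ with a loop depends only on the homology class of the loop. This number is $1$ for $\ell$ and $0$ for $m$, and that proves $i)$.

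The upper bound in (\ref{growth}) is (\ref{upper}). By $i)$ and Lemma \ref{lattice}, the length of $\Sigma_\theta\cap T_r$ is at least $\lambda(r)\geq(r/R)\lambda(R)$ for almost every $r<R$. The coarea formula gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teor1}]
We prove the statement for the surface $\Sigma_\theta$ in any of the spaces $M_\theta$ with $\theta/\pi$ irrational.

\vspace{.2cm}

Claim. {\it The complement of every compact subset of $\Sigma_\theta$ is nonorientable.}

\vspace{.2cm}

Suppose on the contrary that $\Sigma_\theta\cap\{r\geq r_0\}$ can be oriented, for some transverse torus $T_{r_0}$. If $R>r_0$ and $T_R$ is transverse, then $\Sigma_\theta\cap\{r_0\leq r\leq R\}$ is an integral homology between $\Sigma_\theta\cap T_{r_0}$ and $\Sigma_\theta\cap T_R$ inside the product region $\{r_0\leq r\leq R\}$. So all these cycles represent the same class $v\in\mathcal V$. By Lemma \ref{lattice} and the coarea formula,
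\[
Area(\Sigma_\theta\cap U_R)\geq\frac{c_v}{2}(R^2-r_0^2).
\]
But (\ref{growth}) and Lemma \ref{lattice} show that this area is $o(R^2)$. This contradiction proves the claim.

\vspace{.2cm}

It follows that $\Sigma_\theta$ contains infinitely many disjoint M\"obius bands. So it has infinite genus and, as $M_\theta$ is orientable, it is one-sided. By Huber's theorem \cite{huber}, a complete surface on which the negative part of $K$ is integrable has finite topology. Since $K\geq-|A|^2/2$, we conclude that $\int_{\Sigma_\theta}|A|^2=\infty$.
\end{proof}

\begin{remark}
In the flat case, suppose that $\theta/\pi$ is badly approximable, that is, $|n|\,|2\pi p+n\theta|\geq c>0$ for all integers $p$ and $n\neq0$. For $R\geq1$, the lattice of $T_R$ has covolume $2\pi R$ and no nonzero vector shorter than $c'\sqrt R$. So it has a basis of vectors with length comparable to $\sqrt R$, and $\lambda(R)$ is comparable to $\sqrt R$ too. By (\ref{growth}), the preimage of $\Sigma_\theta$ is a properly embedded minimal surface in $\R^3$ whose area in the ball of radius $R$ around the origin is comparable to $R^{5/2}$ for large $R$.
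\end{remark}

\section{Quaternionic line bundles}

In this section and the next one, $\Sigma$ is a surface as in Theorem \ref{teor2} and $V$ is the function of Lemma \ref{lemaV}.

A {\it lift} of $\tau$ to a line bundle $L$ over $X$ is a smooth family of conjugate linear isometries $j:L_x\longrightarrow L_{\tau(x)}$ which preserves the connection. The bundle is {\it real} if it has a lift with $j^2=1$ and {\it quaternionic} if it has a lift with $j^2=-1$. The canonical bundle is real. The dual of a quaternionic bundle is quaternionic, and so is its product with a real bundle.

\begin{lemma}\label{bundles}
\begin{itemize}
\item[$i)$] Every smooth even function $\Theta$ is the curvature of a topologically trivial quaternionic line bundle over $X$.
\item[$ii)$] Let $B$ be a smooth even function with compact support and $\int_XB=2\pi k$, $k\in\Z$. Then there is a real line bundle $E$ with curvature $2B$ which has a parallel unit section outside a compact set.
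\end{itemize}
\end{lemma}

\begin{proof}
As $\Sigma$ is noncompact, it has the homotopy type of a graph. So the sum of two copies of its normal bundle has a nowhere vanishing section. In other words, there is a smooth map $\omega:X\longrightarrow S^1\subset\C$ with $\omega\circ\tau=-\omega$. On $X\times\C$ we define $j(x,\zeta)=(\tau(x),\omega(\tau(x))\overline\zeta)$, so that $j^2=-1$. This map preserves the connection $d-i\beta$ if and only if
\[
\beta+\tau^*\beta=\vartheta,\qquad\mbox{where }\ \vartheta=-i\,d\omega/\omega .
\]
The real form $\vartheta$ is closed and $\tau$-invariant. The form $\Theta\,dA$ is exact, because $X$ is noncompact, and it changes sign under $\tau$. So it has a primitive $\beta_0$ with $\tau^*\beta_0=-\beta_0$. Taking $\beta=\vartheta/2+\beta_0$ we obtain $i)$.

To prove $ii)$, start with a line bundle of total curvature $2\pi k$ which has a parallel unit section outside a disc. Its curvature form differs from $B\,dA$ by a compactly supported form with integral zero. As $X$ is connected, this difference is the differential of a compactly supported $1$-form. After changing the connection by that form, we get a bundle $E_0$ with curvature $B$ and a parallel unit section outside a compact set. The bundle $E=E_0\otimes\overline{\tau^*E_0}$ has curvature $2B$, and the exchange of the two factors is a lift of $\tau$ with square $1$.
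\end{proof}

The next lemma is the only place where the second variation is used. For a Lipschitz function $\rho$ on $X$ with compact support we put
\[
\mathcal E(\rho)=\int_X3|\nabla\rho|^2+q\rho^2 .
\]

\begin{lemma}\label{test}
Let $L$ be a quaternionic line bundle with curvature $\Theta=-K/2+B$. Let $s$ be a smooth section with compact support and $\rho=\sqrt{|s|^2+|s|^2\circ\tau}$. Then
\begin{equation}\label{testineq}
\mathcal E(\rho)\leq16\int_X|\db s|^2+\int_X(4B+V)\rho^2 .
\end{equation}
\end{lemma}

\begin{proof}
Consider the Hopf map, extended to be homogeneous of degree one,
\[
H:\C^2\longrightarrow\R\times\C,\qquad H(z_1,z_2)=\frac{(|z_1|^2-|z_2|^2,\ 2z_1\overline z_2)}{\sqrt{|z_1|^2+|z_2|^2}},\qquad H(0)=0 .
\]
It is Lipschitz, it is invariant under multiplication by unit complex numbers, and $|H(z)|=|z|$. At $z\neq0$ its differential preserves the length of the radial direction, vanishes on $iz$, and doubles lengths on the complex line orthogonal to $z$. The images of these directions are orthogonal. Hence
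\begin{equation}\label{hopf}
|dH(w)|^2\leq4|w|^2-3\big(d|z|(w)\big)^2 .
\end{equation}

Define the section $t=j\circ s\circ\tau$. Then $|t|=|s|\circ\tau$ and $|\nabla t|=|\nabla s|\circ\tau$. The map $u=H(s,t):X\longrightarrow\R^3$, computed in any unit frame of $L$, is well defined and Lipschitz. It has compact support and $|u|=\rho$. Since $j^2=-1$, we have
\[
\big(s(\tau x),t(\tau x)\big)=\big(-j\,t(x),\ j\,s(x)\big).
\]
As $j$ is a conjugate linear isometry, both $|s|^2-|t|^2$ and the Hermitian product $\langle s,t\rangle$ change sign under $\tau$. So the three coordinates of $u$ are odd.

At a point where $\rho>0$, take a unit frame whose covariant derivative vanishes at that point. Then (\ref{hopf}) gives
\[
|\nabla u|^2\leq4(|\nabla s|^2+|\nabla t|^2)-3|\nabla\rho|^2 .
\]
This also holds almost everywhere on $\{\rho=0\}$, because $\nabla u$ and $\nabla\rho$ vanish almost everywhere there. We integrate, and use (\ref{bochner}) and the fact that $\Theta$ is even, to get
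\[
\int_X|\nabla u|^2\leq16\int_X|\db s|^2+\int_X4\Theta\rho^2-3|\nabla\rho|^2 .
\]
Now add the inequalities (\ref{QV}) for the coordinates of $u$. As $4\Theta+2K=4B$, we obtain (\ref{testineq}).
\end{proof}

\section{The main estimate}

\begin{proposition}\label{main}
Let $W\geq0$ be a continuous even function on $X$ such that
\begin{equation}\label{hardy}
\int_XW\rho^2\leq\mathcal E(\rho)
\end{equation}
for every Lipschitz function $\rho$ with compact support. Then $\int_XW<\infty$. If $\Sigma$ is stable, then $\int_XW\leq8\pi$.
\end{proposition}

\begin{proof}
We can assume that $W$ is positive on some closed disc. By (\ref{hardy}), the condition $q\geq 0$ and the Poincar\'e inequality, for each compact set $C\subset X$ there is a constant $c(C)>0$ such that
\begin{equation}\label{poincare}
\int_C\rho^2\leq c(C)\,\mathcal E(\rho).
\end{equation}
Fix a compact domain $C_0$ containing the support of $V$ in its interior. By fact $b)$ and the mean value inequality for subsolutions, there is $c_0>0$ such that
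\begin{equation}\label{mean}
|s|^2\leq c_0\int_{C_0}|s|^2\qquad\mbox{on the support of }V
\end{equation}
for every holomorphic section $s$ of every line bundle over $C_0$ with curvature at most $|K|+W$.

\vspace{.2cm}

Suppose that the conclusion is false. Then we can choose $\delta\in(0,1)$ and an integer $k\geq1$ with
\begin{equation}\label{choice}
(1-\delta)\int_XW>8\pi k\qquad\mbox{and}\qquad 4\,c_0\,c(C_0)\int_XV\leq\delta k .
\end{equation}
In fact, if $\int_XW=\infty$ we take $\delta=1/2$ and $k$ large. If $\Sigma$ is stable and $\int_XW>8\pi$, we take $V=0$, $k=1$ and $\delta$ small. By (\ref{choice}) there is a smooth even function $B$ with compact support such that
\[
0\leq4B\leq(1-\delta)W\qquad\mbox{and}\qquad\int_XB=2\pi k .
\]
Let $s$ be a compactly supported section of a quaternionic bundle with curvature $-K/2+B$. From (\ref{testineq}), (\ref{hardy}) and (\ref{poincare}) we obtain, for every compact set $C$,
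\begin{equation}\label{coercive}
\delta\int_C|s|^2\leq c(C)\Big(16\int_X|\db s|^2+2\int_XV|s|^2\Big).
\end{equation}

By Lemma \ref{bundles}, take a quaternionic bundle $L_-$ with curvature $-K/2-B$ and a real bundle $E$ with curvature $2B$. The two bundles
\[
L_+=L_-\otimes E\qquad\mbox{and}\qquad\Lambda^{1,0}\otimes L_-^*
\]
are quaternionic and have curvature $-K/2+B$. So (\ref{mean}) and (\ref{coercive}) apply to both of them. Outside some compact set $C_1\supset C_0$, the parallel section of $E$ identifies $L_+$ with $L_-$, metrics and connections included.

Fix a smooth function $\chi:X\longrightarrow[0,1]$ which vanishes near $C_1$ and is equal to $1$ outside a compact domain $C_2\supset C_1$. Choose $\varepsilon>0$ with
\begin{equation}\label{epsilon}
128\,\varepsilon\,c(C_2)\max|\nabla\chi|<\delta
\end{equation}
and put $h=\varepsilon\chi$. As $X$ is complete, there is a smooth function $\eta:X\longrightarrow[0,1]$ with compact support such that $\eta=1$ near $C_2$ and $|\nabla\eta|\leq\varepsilon$. Note that $|\nabla\eta|\leq h$.

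Take a compact connected smooth domain which contains the support of $\eta$ in its interior, and extend it to a closed oriented Riemannian surface $Y$. We extend $L_-$ to $Y$ in any way, $E$ as the trivial bundle, and $h$ as the constant $\varepsilon$. The involution $\tau$ does not need to be extended. On $Y$ we have
\[
\deg L_+-\deg L_-=\deg E=2k .
\]
Let $\mathcal Z$ be the complex vector space of pairs $\Psi=(s,\alpha)$, where $s$ is a section of $L_+$ and $\alpha$ is an $L_-$-valued $(0,1)$-form on $Y$, that solve
\begin{equation}\label{system}
\db s=-h\,\alpha,\qquad\db^*\alpha=h\,s .
\end{equation}
These equations make sense because $L_+=L_-$ on the support of $h$. The system is a perturbation of order zero of the elliptic operator $\db\oplus\db^*$. By the Riemann--Roch theorem its index is $\deg L_+-\deg L_-$. Therefore $\dim\mathcal Z\geq2k$. We write $|\Psi|^2=|s|^2+|\alpha|^2$.

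\vspace{.2cm}

Claim 1. {\it There is $\Psi\in\mathcal Z-\{0\}$ such that}
\begin{equation}\label{small}
4\,c(C_0)\int_XV|\Psi|^2\leq\delta\int_{C_0}|\Psi|^2 .
\end{equation}

This is clear if some nonzero element of $\mathcal Z$ vanishes on $C_0$. Otherwise, take $\Psi_1,\dots,\Psi_{2k}\in\mathcal Z$ orthonormal in $L^2(C_0)$. The function $\sum|\Psi_i|^2$ does not change under unitary changes of this family. Given a point, we can make such a change so that all but two of the $\Psi_i$ vanish at that point. As $h=0$ on $C_0$, the sections $s_i$ and $\overline\alpha_i$ are holomorphic there. So (\ref{mean}) gives $\sum|\Psi_i|^2\leq2c_0$ on the support of $V$. Hence one of the $\Psi_i$ satisfies $\int V|\Psi_i|^2\leq(c_0/k)\int V$, and the claim follows from (\ref{choice}).

\vspace{.2cm}

For this solution we put
\[
I=\int_X|\db(\eta s)|^2+|\db^*(\eta\alpha)|^2 .
\]

Claim 2. {\it We have}
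\begin{equation}\label{callias}
I\leq4\int_Yh^2|\Psi|^2\leq4\,\varepsilon\max|\nabla\chi|\int_{C_2}|\Psi|^2 .
\end{equation}

By (\ref{system}) and $|\nabla\eta|\leq h$, both $|\db(\eta s)|$ and $|\db^*(\eta\alpha)|$ are at most $h(|s|+|\alpha|)$. This gives the first inequality. Integrating by parts on $Y$,
\[
\int_Yh^2|s|^2=\int_Y\langle hs,\db^*\alpha\rangle=\int_Y\langle\db(hs),\alpha\rangle=\int_Y\langle\db h\otimes s,\alpha\rangle-\int_Yh^2|\alpha|^2 .
\]
As $dh$ is supported in $C_2$, the second inequality follows.

\vspace{.2cm}

Now apply (\ref{coercive}) to $\eta s$ and $\eta\overline\alpha$, which are compactly supported sections over $X$, and use fact $c)$. For $C=C_0$ and for $C=C_2$ we get
\[
\delta\int_C|\Psi|^2\leq c(C)\Big(16\,I+2\int_XV|\Psi|^2\Big).
\]
The case $C=C_0$ and (\ref{small}) imply that $2\int V|\Psi|^2\leq16\,I$. Then the case $C=C_2$ and (\ref{callias}) give
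\[
\delta\int_{C_2}|\Psi|^2\leq32\,c(C_2)\,I\leq128\,\varepsilon\,c(C_2)\max|\nabla\chi|\int_{C_2}|\Psi|^2 .
\]
From (\ref{epsilon}) we conclude that $\Psi=0$ on $C_2$. Using (\ref{callias}) again, $h\Psi=0$ on $Y$. As $h=\varepsilon$ outside $C_2$, the solution $\Psi$ vanishes identically. This contradiction proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teor2}]
The function $W=q$ satisfies (\ref{hardy}), and $\int_Xq=2\int_\Sigma q$. So Proposition \ref{main} gives $\int_\Sigma q<\infty$ and, in the stable case, the inequality (\ref{4pi}).

\vspace{.2cm}

Suppose that $\Sigma$ is not parabolic. Take a smooth function $\psi\geq0$ on $\Sigma$ with compact support and $\int_\Sigma\psi=1$. Let $D_1\subset D_2\subset\cdots$ be an exhaustion by relatively compact smooth connected open sets containing the support of $\psi$. Let $v_i$ solve $\Delta v_i=-\psi$ in $D_i$ with zero boundary values, extended by $0$. As there is a positive Green function, the $v_i$ increase to a smooth positive function $v$ with $\Delta v=-\psi$. For $i<l$ we have
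\[
\int_\Sigma|\nabla(v_l-v_i)|^2=\int_\Sigma\psi\,(v_l-v_i),
\]
and so $\nabla v_i\rightarrow\nabla v$ in $L^2(\Sigma)$. Let $b>0$ be smaller than the minimum of $v_1$ on the support of $\psi$. Testing the equation of $v_i$ with $\min(v_i,b)$ we get $\int_{\{v_i\leq b\}}|\nabla v_i|^2=b$. The sets $\{v_i\leq b\}$ decrease to $\{v\leq b\}$, and therefore
\[
\int_{\{v\leq b\}}|\nabla v|^2=b\qquad\mbox{and}\qquad\int_\Sigma\frac{|\nabla v|^2}{v^2}\geq\frac1b .
\]
Letting $b\rightarrow0$, the last integral is infinite. On the other hand, if we lift $v$ to $X$, every compactly supported $\rho$ satisfies the Hardy inequality
\[
\int_X|\nabla\rho|^2\geq\int_X\frac{-\Delta\sqrt v}{\sqrt v}\,\rho^2\geq\int_X\frac{|\nabla v|^2}{4v^2}\,\rho^2 .
\]
So $W=3|\nabla v|^2/(4v^2)$ satisfies (\ref{hardy}) and has infinite integral. This contradicts Proposition \ref{main}, and we conclude that $\Sigma$ is parabolic.

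\vspace{.2cm}

It remains to see that $4\pi$ is sharp. Given $a\in(0,1)$, let $P$ be a flat cone of angle $2\pi a$ with its vertex smoothed: we take $f$ concave, with $f(r)=r$ near $0$ and $f'=a$ for $r\geq1$. Its curvature $K_P=-f''/f$ is nonnegative and vanishes for $r\geq1$. Let $\theta>0$ with $\theta/\pi$ irrational. By the proof of Theorem \ref{teor1}, $\Sigma_\theta\subset M_\theta$ is complete, noncompact, one-sided and stable. If $N_z$ is the vertical component of its normal, then
\[
q=K_P(1+N_z^2)\geq2K_P|N_z|\qquad\mbox{and}\qquad|N_z|\,dA=|f\,dr\wedge d\phi| .
\]
The closed form $d\phi-\theta\,dz$ has period $2\pi p$ on the class $pm+n\ell$. By Proposition \ref{existence} $i)$, for almost every $r$,
\[
\int_{\Sigma_\theta\cap T_r}|d\phi|\geq2\pi-\theta\,Length(\Sigma_\theta\cap T_r).
\]
Moreover $\lambda(1)\leq|m|_1\leq2\pi$, so (\ref{growth}) gives $Area(\Sigma_\theta\cap U_1)\leq4\pi$. Hence
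\[
\int_{\Sigma_\theta}q\geq2\int_0^1(-f'')\Big(\int_{\Sigma_\theta\cap T_r}|d\phi|\Big)dr\geq4\pi(1-a)-8\pi\theta\max|f''| .
\]
Taking first $a$ and then $\theta$ small, the right hand side is as close to $4\pi$ as we want.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
A closed $3$-manifold with $Ric>0$ has first Betti number zero, and so it is orientable. The function $q$ is bounded below by a positive constant. If the surface were noncompact, Theorem \ref{teor2} would imply that it has finite area. But a complete noncompact minimal surface immersed in a closed manifold has infinite area, Frensel \cite{frensel}.
\end{proof}

\vspace{.2cm}

The estimates of Theorem \ref{teor2} use only that $q\geq0$ along the surface, and the ambient space does not have to be complete. The noncompactness of $\Sigma$ is needed in (\ref{4pi}): the totally geodesic projective plane in the round $RP^3$ is stable and has $\int q=8\pi$.

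In the two-sided theory, parabolicity comes together with quadratic growth of the area of intrinsic balls, see \cite{mpr}. By (\ref{growth}), the surfaces of Theorem \ref{teor1} have at most quadratic area growth, in spite of their infinite total curvature. Our arguments do not give this property in general.

\begin{problem}
{\it Let $\Sigma$ be a complete one-sided minimal surface of finite index in an orientable $3$-manifold with $Ric\geq0$. Does the area of its intrinsic balls grow at most quadratically?}
\end{problem}

\end{document}
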